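\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\sh}{\mathsf h}
\newcommand{\sff}{\mathsf f}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\meas}{meas}
\renewcommand{\Im}{\operatorname{Im}}

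\title{An estimate of order $\e$ for the complement\\ of primary and secondary KAM tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\small\tableofcontents}

\begin{abstract}
\noindent
\begin{itemize}
\item[(i)] Arnold, Kozlov and Neishtadt \cite{AKN} conjectured that, for a generic analytic system $\e$--close to an integrable one and with at least three degrees of freedom, the points lying on no invariant torus have measure of order $\e$. Biasco and Chierchia \cite{BC17,BC23} obtained the upper bound $\e|\log\e|^a$ for mechanical systems with a generic potential. We remove the logarithm, the genericity hypothesis and the restriction to mechanical systems:

\smallskip
{\bf Theorem} {\sl Let $h$ be real--analytic with definite Hessian. For every real--analytic $f$, the primary and secondary KAM tori of $h(y)+\e f(y,x)$ cover a given bounded region of phase space up to a set of measure $C\e$. The constant depends on $f$ only through its norm and its widths of analyticity.}

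\item[(ii)] The same holds for a prevalent class of Kolmogorov non--degenerate $h$ that need not be convex (\S1).

\item[(iii)] For primary and secondary tori the order $\e$ is exact: when $h$ is convex and $n\ge3$, a matching lower bound holds for an open and dense set of $f$. We prove no lower bound for the complement of all invariant tori.

\item[(iv)] The proof rests on a twist estimate at simple resonances that is uniform over all analytic secular potentials, however degenerate (\S\S4--6). It is applied at every dyadic distance from the double resonances, and the losses form a convergent series (\S\S2, 7).
\end{itemize}
\end{abstract}

\section{Setting and Main Theorem}

Fix $n\ge2$, an open ball $\Omega\subset\R^n$ and $0<r,s\le1$. For a real set $D$ we write $D_r$ for its complex $r$--neighbourhood, and $\Omega'$ is the closed real $r$--neighbourhood of $\Omega$. We study
\begin{equation}\label{H}
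H(y,x)=h(y)+\e f(y,x),\qquad 0<\e\le1,
\end{equation}
where $h$ and $f$ are real--analytic and bounded on $\Omega_{2r}\times\T^n_s$, with $|f|\le1$ there. For integer vectors $|k|$ is the $1$--norm; otherwise $|\cdot|$ is the Euclidean norm. The letters $C,c$ denote positive constants, depending only on the fixed data of the statement being proved, and $a\asymp b$ means $ca\le b\le Ca$.

\begin{definition}[KAM tori]
A {\sl KAM torus} is an analytic Lagrangian invariant $n$--torus on which the flow is analytically conjugate to a Diophantine linear flow. Its {\sl rank} is the rank of the map induced on first homology by the projection to $\T^n$. We call it {\sl primary} if the rank is $n$ and {\sl secondary} if it is $n-1$. We denote by $\mathcal N_\e$ the set of points of $\Omega\times\T^n$ lying on no primary or secondary KAM torus of $H$.
\end{definition}

\begin{definition}[The class $\cH$ of integrable parts]
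We write $h\in\cH$ if:

\smallskip\noindent
(H1) $\det h''\ne0$ on $\Omega'$;

\smallskip\noindent
(H2) there are $C,\tau>0$ such that, for all linearly independent $k,l\in\Z^n$, all $t_1>0$ and all $t_3\ge t_2>0$,
\[
\meas\{y\in\Omega':\ |k\cdot h''k|\le t_1,\ |k\cdot h'|\le t_2,\ |l\cdot h'|\le t_3\}\le C(|k|+|l|)^\tau t_1t_2t_3 .
\]
\end{definition}

The following proposition is proved in Appendix~\ref{appA}.

\begin{proposition}\label{class}
{\rm(i)} If $h''$ is definite on $\Omega'$, then $h\in\cH$.

{\rm(ii)} For every $h$, the function $h(y)+v\cdot y+\frac12Sy\cdot y$ satisfies {\rm(H2)} for almost every vector $v$ and symmetric matrix $S$. Thus $\cH$ is prevalent among the functions satisfying {\rm(H1)}.
\end{proposition}

\begin{theorem}[Main Theorem]\label{main}
Let $h\in\cH$. There is $C=C(h,\Omega,r,s)$ such that, for all $f$ and $\e$ as in \eqref{H},
\[
\meas\mathcal N_\e\le C\e .
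\]
In particular this holds for $\frac12|y|^2+\e f(x)$ with an arbitrary real--analytic potential.
\end{theorem}

\begin{theorem}\label{lower}
Assume {\rm(H1)}. Suppose that $h'(y_0)$ is orthogonal to a rank--two lattice $\Lambda\subseteq\Z^n$ for some $y_0\in\Omega$, and that $h''(y_0)$ is definite on the span of $\Lambda$. Then for an open and dense set of $f$, in the sup norm, there is $c=c(f)>0$ such that $\meas\mathcal N_\e\ge c\e$ for all small $\e$. The same is true within the class of potentials $f(x)$.
\end{theorem}

If $h''$ is definite, the hypothesis of Theorem~\ref{lower} always holds for $n\ge3$, because $h'(\Omega)$ contains a rational vector. For $n=2$ it holds when $h'$ vanishes somewhere in $\Omega$. In these cases $\meas\mathcal N_\e\asymp\e$ for generic $f$.

\begin{remark}[Earlier work]
(i) Classical KAM theory gives $\meas\mathcal N_\e\le C\sqrt\e$; see \cite{AKN,BC18}. Secondary tori at one simple resonance, away from separatrices and from zeros of the twist, were constructed in \cite{MNT}. That paper also describes the tori at double resonances which we use for Theorem~\ref{lower}.

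(ii) The bound $\e|\log\e|^a$ is the main theorem of \cite{BC17}. The best result known to us is \cite{BC23}, whose preprint version has $a=11n+4$. Both concern $\frac12|y|^2+\e f(x)$ and require lower bounds on the Fourier coefficients of $f$, together with Morse conditions on its resonant averages. This excludes, for instance, every trigonometric polynomial. An extension to $h(y)+\e f(x)$, with $h$ convex and $f$ generic, is outlined in \cite{BBCZ}, where action--dependent perturbations are left open.

(iii) The general plan (average, pass to action--angle variables, bound the twist, apply a quantitative KAM theorem) is that of \cite{BC17,BC23}. There the twist comes from the logarithmic singularity at a non--degenerate saddle, which is why genericity is needed. Theorems~\ref{iso} and \ref{twist} below replace that argument.
\end{remark}

\begin{remark}[Scope]
(i) Theorem~\ref{main} also covers quasi--convex $h$. For a suitable real $\lambda$ the function $e^{\lambda h}$ has definite Hessian, and $e^{\lambda H}=e^{\lambda h}+O(\e)$ has the same KAM tori as $H$.

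(ii) Theorem~\ref{main} is the upper bound conjectured in \cite{AKN}, for Kolmogorov non--degenerate systems. The conjectured lower bound concerns the complement of tori of {\sl all} ranks, and Theorem~\ref{lower} does not give it. Nor do we recover the exponentially small estimates that \cite{BC23} obtains, for generic potentials, far from double resonances.
\end{remark}

\section{Dyadic geometry of resonances}\label{geo}

In proving Theorem~\ref{main} we may assume $\e$ small. Put $y=\sqrt\e\,p$ and divide $H$ by $\e$. We obtain $\sh(p)+\sff(p,x)$, where
\[
\sh'(p)=\e^{-1/2}h'(y),\qquad \sh''(p)=h''(y),\qquad |\sh'''|\le C\sqrt\e,\qquad |\sff|\le1 .
\]
The original measure becomes $\meas_\e:=\e^{n/2}\meas$. Let $M$ be a bound for $|h''|$ on $\Omega_r$.

Let $R_0$ be a large power of $2$, independent of $\e$ and $f$. Let $R_1$ be the largest power of $2$ not exceeding $\e^{-9/20}$. At the scale $R\in[R_0,R_1]$ we use the Fourier cut--off
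\[
K_R:=\exp\sqrt{\log R},
\]
which grows faster than every power of $\log R$ and more slowly than every power of $R$.

Let $Q$ be a dyadic cube of side $R$ and centre $p_Q$, and let $Q^*$ be the real ball of radius $2nR$ about $p_Q$. An integer vector $k$ is {\sl resonant for $Q$} if
\[
0<|k|\le K_R\qquad\text{and}\qquad |k\cdot\sh'(p_Q)|<16nMRK_R .
\]
We call $Q$ {\sl doubly resonant} if it has two independent resonant vectors.

Start from the cubes of side $R_1$ that meet $\e^{-1/2}\Omega$. {\sl Keep} a cube if it is not doubly resonant. Otherwise divide it into $2^n$ cubes and repeat, unless its side is $R_0$, in which case {\sl discard} it. The kept and discarded cubes cover $\e^{-1/2}\Omega$.

\begin{lemma}\label{cubes}
Let $R<R_1$. If $Q$ is a kept or discarded cube of side $R$, there are independent $l_1,l_2\in\Z^n$ with $|l_i|\le CK_R$ and $|l_i\cdot\sh'|\le CRK_R$ on $Q^*$. The union of these cubes has $\meas_\e$ at most $C\e R^2K_R^C$.
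\end{lemma}

\begin{proof}
The parent of $Q$ is doubly resonant and $|\sh''|\le M$, which gives the first claim. For the second, apply (H2) to each pair $(l_1,l_2)$ with $t_1=CK_R^2$ and $t_2=t_3=C\sqrt\e RK_R$.
\end{proof}

In particular the discarded cubes have $\meas_\e\le C\e$.

\section{Normal forms}\label{nf}

We use the following special case of P\"oschel's Normal Form Lemma \cite[\S2]{Po}, applied with angular width $s/2$.

\begin{lemma}\label{NF}
There is $C=C(n,s,M)$ with the following property. Let $\varrho,K\ge C$, and let $\sh,\sff$ be real--analytic on $\{|p-p_0|<\varrho\}\times\T^n_s$, with $|\sh''|\le M$ and $|\sff|\le1$. Let $\Lambda\subseteq\Z^n$ be a lattice such that $|k\cdot\sh'(p_0)|\ge2M\varrho K$ whenever $k\notin\Lambda$ and $|k|\le K$. Then there is a real--analytic symplectic embedding $\Psi$ of $\{|p-p_0|<\varrho/2\}\times\T^n_{s/12}$ such that
\[
(\sh+\sff)\circ\Psi=\sh+g+\sff_*,\qquad |g-g_0|\le C\varrho^{-2},\qquad |\sff_*|\le Ce^{-Ks/12}.
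\]
Here $g$ has Fourier modes only in $\Lambda$, and $g_0$ is the sum of the modes of $\sff$ with $k\in\Lambda$, $|k|\le K$. The map $\Psi$ is a composition of Hamiltonian flows and moves $p$ by at most $C/\varrho$.
\end{lemma}

On a kept cube $Q$ we apply the lemma with $p_0=p_Q$, $\varrho=8nR$ and $K=K_R$. The lattice is either $\{0\}$ or $\Z k$, with $k$ primitive and resonant for $Q$. Since $\Psi$ is an embedding that moves $p$ by less than $1$, it maps $2Q\times\T^n$ onto a set containing $Q\times\T^n$, where $2Q$ is the concentric double of $Q$. It also preserves volume and rank. So it suffices to find tori of $\sh+g+\sff_*$ through most points of $2Q\times\T^n$.

Write $g=\bar g(p)+\tilde g(p,k\cdot x)$, where $\bar g$ is the average, and put $\sh_1=\sh+\bar g$. On the complex ball $|p-p_Q|\le2nR$, Cauchy's estimates give
\begin{equation}\label{h1}
|\sh_1'-\sh'|\le CR^{-1},\qquad |\sh_1''-\sh''|\le CR^{-2},\qquad |\sh_1'''|\le C(\sqrt\e+R^{-3}).
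\end{equation}
In particular $|\det\sh_1''|\ge c$ on $Q^*$. If $\Lambda=\{0\}$, then $\tilde g=0$. If $\Lambda=\Z k$, the exponential decay of the Fourier coefficients gives
\begin{equation}\label{mu}
|\tilde g(p,q)|\le C\mu\quad\text{for }|\Im q|<s/24,\qquad \mu:=|k|^{-2(\tau+n+5)} .
\end{equation}

\section{The integrable structure at simple resonances}

\subsection{A lower bound for the variation of the period}

\begin{theorem}[Non--isochronicity]\label{iso}
Given $B\ge1$ and $0<\sigma\le1$, there are $\theta_0,C_*>0$ with the following property. Let $\cI$ be a compact interval of length at most $B$. Let $G$ be real--analytic, with $|G|\le B$ on $\cI_\sigma$ and $G'=0$ at both ends of $\cI$. Let $0<\theta\le\theta_0$. For $0\le u\le\theta$ let $q_-(u)<q_+(u)$ be simple roots of $G=u$ in $\cI$, continuous in $u$, with $G<u$ between them. Assume that
\[
T(u):=\int_{q_-(u)}^{q_+(u)}\frac{dq}{\sqrt{u-G(q)}}
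\]
extends holomorphically to $|u|<\theta$ with $|T|\le1/\theta$. Then
\begin{equation}\label{osc}
\max_{[0,\theta]}|T-T(0)|\ge\exp\big(-|\log\theta|^{C_*}\big).
\end{equation}
\end{theorem}

\begin{corollary}\label{isoW}
Given $B$ and $\sigma$, there are $\kappa_0,\theta_0,C_*>0$ with the following property. Let $W(t,q)$ be real--analytic on $\{|t|<4B\}\times\T_\sigma$, with $|W(t,q)-t+V(q)|\le\kappa_0$ for some function $V$ bounded by $B$. For $0\le t\le\theta\le\theta_0$ let $q_\pm(t)$ be simple zeros of $W(t,\cdot)$, continuous in $t$, with $W>0$ between them. If $T(t):=2\frac d{dt}\int_{q_-}^{q_+}\sqrt W\,dq$ extends holomorphically to $|t|<\theta$ with $|T|\le1/\theta$, then \eqref{osc} holds.
\end{corollary}

\subsection{The Twist Theorem}

Consider a Hamiltonian $N(P,\xi,q)$ with one degree of freedom $(P,q)\in\R\times\T$ and parameters $\xi\in\R^{n-1}$. A point is {\sl $\delta$--regular} if its orbit is closed and $|\nabla_{P,q}N|\ge\delta$ along it. Near such an orbit the energy is a function $E(\cA,\xi)$ of the action $\cA=\frac1{2\pi}\oint P\,dq$ and of $\xi$. The {\sl twist} is the modulus of the determinant of the $n\times n$ Hessian of $E$.

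\begin{theorem}[Uniform twist]\label{twist}
Given $n$, $B\ge1$ and $0<\sigma\le1$, there are $c_1,C>0$ and $\rho_0>1$ with the following property. Let $\rho\ge\rho_0$, write $p=(P,\xi)$, and let $N=\sh(p)+g(p,q)$ be real--analytic on $\{|p|<\rho\}\times\T_\sigma$, with
\[
|g|\le B,\qquad |\sh''|\le B,\qquad |\det\sh''(0)|\ge1/B .
\]
Call a real point {\rm good} if it is $\rho^{-C}$--regular, its orbit stays in $|p|<\rho/2$, and its twist is at least $\exp(-\log^C\rho)$.

\smallskip\noindent
{\bf Part I.} If $|\sh_P(0)|\ge\rho$, every point with $|p|\le c_1\rho$ is good.

\smallskip\noindent
{\bf Part II.} If $|\sh_{PP}(0)|\ge1/B$, the points with $|p|\le c_1\rho$ that are not good have measure at most $C\rho^{n-9/4}$.
\end{theorem}

Nothing is assumed on $g$ except an upper bound. The next two sections contain the proofs.

\section{Proof of the non--isochronicity theorem}

Put $L=|\log\theta|$ and suppose that \eqref{osc} fails, with $C_*$ large. We shall show that $T$ is then analytic on larger and larger discs, which is impossible. The classical facts (M1)--(M3) are listed in Appendix~\ref{appC}.

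\subsection{Abel inversion}

Continue $q_\pm(u)$ as simple roots to a maximal interval $[0,u_*)$. They cannot cross the ends of $\cI$, so $\theta<u_*\le B$. Put
\[
x_\pm(u)=|q_\pm(u)-q_\pm(0)|,\qquad w=x_++x_- .
\]
Then $w\le B$, and $x_\pm(u)\ge cu$ because $|G'|\le C$. Let $\fm$ be the image under $-G$ of Lebesgue measure on $(q_-(0),q_+(0))$. We have
\begin{equation}\label{Tsplit}
T(u)=\int\frac{d\fm(v)}{\sqrt{u+v}}+\int_0^u\frac{w'(v)\,dv}{\sqrt{u-v}} .
\end{equation}
As in the classical recovery of a potential from its periods \cite[\S12]{LL}, we apply the operator
\begin{equation}\label{Abel}
\cJ\phi(u):=\frac1\pi\int_0^u\frac{\phi(v)\,dv}{\sqrt{u-v}}=\frac{\sqrt u}\pi\int_0^1\frac{\phi(tu)\,dt}{\sqrt{1-t}} .
\end{equation}
It maps the last term of \eqref{Tsplit} to $w$, and $(u+v)^{-1/2}$ to $\frac2\pi\arctan\sqrt{u/v}$. Hence $w=\tilde w+\Delta$, where
\[
\Delta:=\cJ\big(T-T(0)\big),\qquad \tilde w(0)=0,\qquad \tilde w'(u)=\frac1\pi\int\frac{\sqrt u}{\sqrt v\,(u+v)}\,d\fm(v).
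\]
The function $\tilde w$ is holomorphic off $(-\infty,0]$. Let $b>0$. Since $\fm\ge0$, we have $|\tilde w'(u)|\le3\tilde w'(b)$ for $|u-b|\le b/2$, and $\sqrt{u/b}\le\tilde w'(u)/\tilde w'(b)\le\sqrt{b/u}$ for $0<u\le b$. With $\kappa:=\sigma/(20B)$ it follows that
\begin{equation}\label{harnack}
\tfrac12\tilde w(b)\le b\tilde w'(b)\le\tfrac32\tilde w(b),\qquad
|\tilde w'(u)-\tilde w'(b)|\le\tfrac12\tilde w'(b)\quad\text{for }|u-b|\le\kappa b .
\end{equation}

\subsection{Continuation to higher energies}

\begin{lemma}\label{up}
There is $c_0>0$ such that, if $\theta\le b<u_*$ and $|\Delta|\le\eta\le e^{-L^4}$ on $[0,b]$, then $(1+c_0)b<u_*$ and $|\Delta|\le\eta^{c_0}$ on $[0,(1+c_0)b]$.
\end{lemma}

\begin{proof}
It suffices to extend $q_\pm$ holomorphically to a disc $|u-b|<cb$, with values in $\cI_\sigma$. Indeed, the roots then remain simple, $\Delta=w-\tilde w$ is holomorphic and bounded on that disc, and (M1) applies.

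\smallskip\noindent
{\sl Step 1: uniformization.} Let $\ell=b\tilde w'(b)$. By \eqref{harnack}, $c\theta\le\ell\le2B$. Let $U$ be the component containing $q_+(b)$ of
\[
\{q\in\C:\ |q-q_+(b)|<\kappa\ell,\ |G(q)-b|<\kappa b\}.
\]
It is symmetric about $\R$, and simply connected by the maximum principle. Let $\alpha$ map the unit disc conformally onto $U$, with $\alpha(0)=q_+(b)$ and $\alpha'(0)>0$. Since $U$ contains a disc of radius $c\theta$ about $q_+(b)$, we have $\alpha'(0)\ge c\theta$. Define
\[
F=G\circ\alpha,\qquad \beta=\alpha-\tilde w\circ F-\big(q_+(0)-q_-(0)\big),\qquad \cR=G\circ\beta-F .
\]
By \eqref{harnack} and the choice of $\kappa$, both $\alpha$ and $\beta$ take values in $\cI_{\sigma/2}$. For $\zeta\in(-1,0]$ we have $F(\zeta)\in(0,b]$ and $\alpha(\zeta)=q_+(F(\zeta))$. Therefore
\begin{equation}\label{beta}
\beta(\zeta)=q_-(F(\zeta))+\Delta(F(\zeta)),\qquad -1<\zeta\le0,
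\end{equation}
and $|\cR|\le C\eta$ on this radius. Put $\varrho=1-L^{-2}$. By (M1) and Cauchy's estimate,
\[
|\cR|+|\cR'|\le e^{-cL^2}\qquad\text{for }|\zeta|\le\varrho .
\]

\noindent
{\sl Step 2: $\beta$ is univalent on $|\zeta|\le\varrho$.} If $\beta(\zeta_1)=\beta(\zeta_2)$, then $F(\zeta_1)-F(\zeta_2)=\cR(\zeta_2)-\cR(\zeta_1)$. Hence
\[
|\alpha(\zeta_1)-\alpha(\zeta_2)|=|\tilde w(F(\zeta_1))-\tilde w(F(\zeta_2))|\le C\theta^{-1}e^{-cL^2}|\zeta_1-\zeta_2| .
\]
By (M2) the left side is at least $c\theta L^{-4}|\zeta_1-\zeta_2|$, so $\zeta_1=\zeta_2$.

Since $q_-$ decreases, \eqref{beta} gives $\beta(0)-\beta(-\frac12)\le2\eta$. If $\beta'(0)>0$, then $\beta$ increases on the real diameter and (M2) yields $\beta'(0)\le C\eta$. In all cases $\beta'(0)\le\alpha'(0)/2$. Thus the number $X:=\tilde w'(b)F'(0)=\alpha'(0)-\beta'(0)$ satisfies
\begin{equation}\label{X}
\alpha'(0)\le2X,\qquad|\beta'(0)|\le3X .
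\end{equation}

\noindent
{\sl Step 3: $X\ge c\ell$.} The map
\[
\Phi=\Big(\frac{\alpha-\alpha(0)}{\kappa\ell},\ \frac{F-b}{\kappa b}\Big)=\sum_j\Phi_j\zeta^j
\]
takes values in the unit bidisc, and its maximum norm tends to $1$ as $|\zeta|\to1$. The oscillation of $G$ on $\cI$ is at least $\theta$. By Jensen's formula, $G$ therefore takes each value at most $CL$ times in $\cI_{\sigma/2}$. The area formula gives $\sum j|\Phi_j|^2\le CL$, whence
\[
\int_0^{2\pi}|\Phi(e^{it})-\Phi(\varrho e^{it})|^2dt\le2\pi(1-\varrho)\sum j|\Phi_j|^2\le C/L .
\]
So the maximum norm of $\Phi$ is at least $\frac12$ on nine tenths of the circle $|\zeta|=\varrho$. By the integral estimate in (M2) and by \eqref{X}, we have $|\alpha-\alpha(0)|+|\beta-\beta(0)|\le CX$ on nine tenths of the same circle. There we also have $|\tilde w\circ F-\tilde w(b)|\le CX$. At a point of both sets, either $|\alpha-\alpha(0)|\ge\kappa\ell/2$ or, by \eqref{harnack}, $|\tilde w\circ F-\tilde w(b)|\ge\kappa\ell/4$. In both cases $X\ge c\ell$.

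\smallskip\noindent
{\sl Step 4: inversion.} We have shown that $F'(0)\ge cb$, while $|F-b|<\kappa b$. Hence $F$ and $F+\cR$ have holomorphic inverses on a disc $|u-b|<c'b$, with values near $0$. The function $\alpha\circ F^{-1}$ extends $q_+$. The function $\tilde q=\beta\circ(F+\cR)^{-1}$ satisfies $G(\tilde q(u))=u$. For real $u$ near $b-c'b/2$, \eqref{beta} shows that $\tilde q(u)$ is real and within $\eta$ of a point of $[q_-(b),q_-(0)]$ whose distance from the ends is at least $c\theta$. Since $G$ is injective on that interval, $\tilde q(u)=q_-(u)$. Thus $\tilde q$ extends $q_-$.
\end{proof}

\subsection{Doubling the disc of analyticity}

Call $d\in[\theta,u_*)$ {\sl admissible} if $T$ extends holomorphically from $[0,d)$ to $|u|<d$ with $|T|\le1/\theta$. By hypothesis $\theta$ is admissible. Since $u_*\le B$, the next lemma gives a contradiction and proves Theorem~\ref{iso}.

\begin{lemma}
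If $d$ is admissible, so is $2d$.
\end{lemma}

\begin{proof}
Put $A=L^{30}$. By (M1), both $|T-T(0)|$ and $|\Delta|$ are at most $\exp(-cL^{C_*-1})$ on $[0,\max\{\theta,d/2\}]$. Apply Lemma~\ref{up} $O(\log L)$ times. If $C_*$ is large enough, we obtain
\begin{equation}\label{far}
A^{16}d<u_*,\qquad |\Delta|\le e^{-L^4}\quad\text{on }[0,A^{16}d].
\end{equation}

\noindent
{\sl Step 1: the type of a turning point.} Fix a sign, write $G(q_\pm(0)\pm x)=\sum_{j\ge1}a_jx^j$ and $x(u)=x_\pm(u)$, and put
\[
r_1(u)=\frac u{|a_1|},\quad r_2(u)=\Big(\frac u{|a_2|}\Big)^{1/2},\quad r_3(u)=\inf_{j\ge3}\Big(\frac u{|a_j|}\Big)^{1/j},\quad r=\min\{r_1,r_2,r_3\}.
\]
The series converges for $|x|<r(u)$, and we use it to define $G$ there. We claim that
\begin{equation}\label{xr}
\tfrac12r(u)\le x(u)\le CL^2r(u),\qquad\theta\le u<u_* .
\end{equation}
The first inequality follows by summing the series. For the second, note that $|G|\le u$ on the segment $[0,x(u)]$. Consider the ellipse with foci at its ends and Bernstein parameter $e^t$. For $t\le c$ the two--constants theorem gives $|G|\le u(B/u)^{Ct}$ inside it. Taking $t=c/L$, we get $|G|\le2u$ on the disc $|x|\le cx(u)/L^2$. Cauchy's estimates then give \eqref{xr}.

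The {\sl type} at $u$ is the least $i$ with $r_i(u)=r(u)$. It is a non--decreasing function of $u$, so the two turning points change type at most four times in all. Hence there is $u_0\in\{Ad,A^4d,\dots,A^{13}d\}$ such that both types are constant on $[u_0,A^3u_0]$. Put
\[
\lambda=Au_0,\qquad D=A^2u_0 .
\]

\noindent
{\sl Step 2: type $2$.} Suppose that one side has type $2$, and let $r=r_2(\lambda)$. Comparison at the two ends of $[u_0,A^3u_0]$ gives $|a_1|r\le A^{-1/2}\lambda$ and $|a_j|r^j\le A^{2-j}\lambda$ for $j\ge3$. Thus
\[
G=\lambda\big(\pm(x/r)^2+O(A^{-1/2})\big)\qquad\text{for }|x|\le r .
\]
The sign is $+$, because $G\ge0$ on $[0,r/2]$ by \eqref{xr}. For $|u|\le\lambda/2$ the equation $G=u$ has exactly two roots in $|x|<r$, and for $u\ge0$ they are the two turning points. Therefore $T(u)=\frac12\oint_{|x|=r}(u-G)^{-1/2}dx$, for the appropriate branch. This function is holomorphic and bounded by $C\theta^{-1/2}$ on $|u|<\lambda/2$, so $2d$ is admissible.

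From now on each side has type $1$ or $3$.

\smallskip\noindent
{\sl Step 3: removing the sides of type $1$.} On such a side, rescaling $x$ by $r_1(A^3u_0)$ and $G$ by $A^3u_0$ gives a series $x+\dots$ with coefficients bounded by $1$. So $x(u)$ extends to a bounded univalent function on $|u|<cA^3u_0$, and $|x'(u)|\le C/D$ for $|u|\le D$. The segment $[x(-D),0]$ corresponds to an end segment of $[q_-(0),q_+(0)]$. Put
\[
T_1(u)=\sum_{\text{type }1}\int_{-D}^u\frac{x'(v)\,dv}{\sqrt{u-v}},\qquad w_3=\sum_{\text{type }3}x_\pm .
\]
The function $T_1$ is holomorphic and bounded by $C\theta^{-1/2}$ on $|u|<D$. Let $\fm_1\ge0$ be what is left of $\fm$ after those end segments are removed. Subtract $T_1$ from \eqref{Tsplit}, apply $\cJ$ and divide by $\sqrt u$:
\begin{equation}\label{key}
\frac{w_3(u)}{\sqrt u}+\int k_v(u)\,d\fm_1(v)=\frac{\cJ(T(0)-T_1)(u)}{\sqrt u}+\frac{\Delta(u)}{\sqrt u},
\qquad k_v(u):=\frac{2\arctan\sqrt{u/v}}{\pi\sqrt u}.
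\end{equation}
By \eqref{Abel}, each $k_v$ is completely monotone. For the same reason the first term on the right is holomorphic and bounded by $C/\theta$ on $|u|<D$.

\smallskip\noindent
{\sl Step 4: a divided difference.} Let $m=\lceil L^2\rceil$ and
\[
\cL\phi:=\phi(u_0)+2\sum_{j=1}^m(-1)^j\binom{2m}{m+j}\binom{2m}m^{-1}\phi(u_0+j^2\lambda).
\]
All coefficients are bounded by $2$, and all nodes lie in $[u_0,D/2]$. Up to a factor, $\cL\phi$ is the central difference of order $2m$ of $j\mapsto\phi(u_0+j^2\lambda)$, so $\cL$ annihilates polynomials of degree less than $m$. It is therefore a positive multiple of $(-1)^m$ times the $m$--th divided difference. In particular $\cL k_v\ge0$ for all $v$.

Apply $\cL$ to \eqref{key}. By Taylor's formula and \eqref{far}, the right side contributes at most $Cm\theta^{-1}(2^{-m}+e^{-L^4})$. Hence
\begin{equation}\label{key2}
\cL\big(w_3/\sqrt u\big)+\int\cL k_v\,d\fm_1(v)\le\theta^2 .
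\end{equation}
On a side of type $3$ we have $r_3(u)\le(u/u_0)^{1/3}r_3(u_0)$ for $u\ge u_0$. By \eqref{xr}, at every node other than $u_0$,
\[
x(u)/\sqrt u\le CL^2A^{-1/6}\,x(u_0)/\sqrt{u_0}.
\]
Since $mL^2A^{-1/6}=O(1/L)$, we get $\cL(x/\sqrt u)\ge\frac12x(u_0)/\sqrt{u_0}\ge c\sqrt\theta$. This contradicts \eqref{key2}. So both sides have type $1$, and $w_3=0$.

For $v\le u_0$ we have $k_v(u_0)\ge\frac12u_0^{-1/2}$, while $k_v\le\lambda^{-1/2}$ at the other nodes. Thus $\cL k_v\ge\frac14u_0^{-1/2}$, and \eqref{key2} gives $\fm_1([0,u_0])\le4\theta^2\sqrt{u_0}$. Now $G=-D$ at both ends of the interval that defines $\fm_1$. If $G$ exceeded $-u_0/2$ on that interval, then $|G'|\le C$ would force $\fm_1([0,u_0])\ge cu_0$, which is too large. Hence $\fm_1$ is supported in $v\ge u_0/2$. It follows that $T=T_1+\int(u+v)^{-1/2}d\fm_1$ is holomorphic and bounded by $C\theta^{-1/2}$ on $|u|<u_0/4$. So $2d$ is admissible.
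\end{proof}

\subsection{Proof of Corollary~\ref{isoW}}

For small $\kappa_0$, the function $W(\cdot,q)$ has a unique zero $G(q)$. It is real--analytic, with $|G|\le2B$. For $|t|\le3B$ we can write
\[
\frac{W_t}{\sqrt W}=\frac{b(t,q)}{\sqrt{t-G(q)}},\qquad b=1+O(\kappa_0)\ \text{holomorphic}.
\]
Choose a point $q_*$ of absolute maximum of $G$ such that $q_\pm(\theta)\in\cI_0:=[q_*,q_*+2\pi]$. Define
\[
\tilde b(t,q)=\frac1\pi\int_0^1\frac{b\big(G(q)+z(t-G(q)),q\big)}{\sqrt{z(1-z)}}\,dz,\qquad
\Theta(q)=\int_{q_*}^q\tilde b(G(q),x)\,dx .
\]
Then $\Theta(q)=q-q_*+O(\kappa_0)$ on $(\cI_0)_\sigma$. So $\Theta^{-1}$ is holomorphic on $\cI_{\sigma/4}$, where $\cI=\Theta(\cI_0)$.

For $t\le\theta$ let $O_t=\{q\in(q_-(\theta),q_+(\theta)):G(q)<t\}$. At both ends of each component of $O_t$ we have $G=t$. Therefore
\[
\int_{O_t}\Theta'(q)\,dq=\int_{O_t}\tilde b(t,q)\,dq .
\]
By Fubini's theorem, these two functions of $t$ are the Abel transforms, with lower limit $-\infty$, of
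\[
\int_{O_t}\frac{\Theta'(q)\,dq}{\sqrt{t-G(q)}}\qquad\text{and}\qquad\int_{O_t}\frac{b(t,q)\,dq}{\sqrt{t-G(q)}} .
\]
The Abel transform is injective. Hence, on $[0,\theta]$, $T$ is exactly the period function of the potential $G\circ\Theta^{-1}$ on $\cI$, and Theorem~\ref{iso} applies. \qed

\section{Proof of the Twist Theorem}

Put $L=\log\rho$. Since $|\sh'''|\le C/\rho$ for $|p|\le\rho/2$, we have $|\det\sh''|\ge1/(2B)$ on a complex ball of radius $c\rho$.

\subsection{Points far from the resonance, and Part I}

Let $r_*$ be a large constant. Let $p_0$ be real, with $|p_0|\le c_1\rho$ and $\gamma:=|\sh_P(p_0)|\ge100Br_*$. For complex $(I,\xi)$ within $2r_*$ of $p_0$, Rouch\'e's theorem solves $N(P,\xi,q)=\sh(I,\xi)$ by a holomorphic function $P=I+O(B/\gamma)$. The real orbits are thus graphs over $q$, on which $|N_P|\ge1$, and $\cA=I+O(B/\gamma)$. Inverting, we find $E(\cA,\xi)=\sh(\cA,\xi)+O(B)$ within distance $r_*$ of $p_0$. By Cauchy's estimate, $E''=\sh''+O(r_*^{-2})$ at our orbit. So the twist is at least $c$ and the point is good. If $c_1$ is small, this proves Part I.

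For Part II it remains to treat the points with $|\sh_P|\le100Br_*$, and we assume that there are some. Changing the sign of $N$ if necessary, we take $\sh_{PP}(0)>0$.

\subsection{The effective potential}

If $c_1$ is small, the equation $\sh_P=0$ has a holomorphic solution $P_*(\xi)$ for $|\xi|<10c_1\rho$. Let $\hat h(\xi)$ and $a(\xi)$ be the values of $\sh$ and $\sh_{PP}$ at $(P_*(\xi),\xi)$. Then $|a|\asymp1$. The matrix $\hat h''$ is a Schur complement of $\sh''$, so it is bounded and has a bounded inverse.

Put $X=P-P_*(\xi)$ and $e=E-\hat h(\xi)$. Both are bounded at the points under study. For $X$ in any fixed complex disc,
\[
N=\hat h+\tfrac12aX^2+g(P_*,\xi,q)+O(1/\rho).
\]
By the holomorphic Morse lemma,
\begin{equation}\label{morse}
N=\hat h(\xi)+\tfrac12a(\xi)\tilde X^2+G(\xi,q),\qquad \tilde X=X+O(1/\rho),\qquad |G|\le C .
\end{equation}
Split $X$ into its even and odd parts as a function of $\tilde X$. For $e$ in any fixed disc, the solutions of $N=\hat h+e$ are then
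\begin{equation}\label{W}
X=Y\pm\sqrt W,\qquad Y=O(1/\rho),\qquad W=\frac2{a(\xi)}\big(e-G(\xi,q)\big)\big(1+O(1/\rho)\big),
\end{equation}
with $Y$ and $W$ holomorphic in $(e,\xi,q)$. By \eqref{morse}, for fixed $\xi$ and measurable $Z\subseteq[-C,C]$,
\begin{equation}\label{area}
\meas\{(P,q):\ e\in Z\}\le C(\meas Z)^{1/2}.
\end{equation}

\subsection{The exceptional set}

Let $G_j(\xi)$ be the Fourier coefficients of $G$, let $m=\lceil20L/\sigma\rceil$, and put
\[
G^\flat(\xi,q)=\sum_{|j|<m}G_j(\xi)e^{ijq}+2e^{-\sigma m}\cos mq .
\]
Then
\begin{equation}\label{trunc}
|G-G^\flat|+|G_q-G^\flat_q|\le\rho^{-8}\qquad\text{for }|\Im q|\le\sigma/2 .
\end{equation}
Since $|G_j|\le Ce^{-\sigma|j|}$, the last term of $G^\flat$ dominates when $|\Im q|\ge C$. So the $2m$ critical points of $G^\flat$ in $\C/2\pi\Z$ lie in $|\Im q|\le C$, and so do the $2m$ roots of $G^\flat=e$ for bounded $e$. The critical values are $O(e^{CL})$. Let $\Pi(e,\xi)$ be the monic polynomial in $e$ whose roots they are. It is real--analytic in $\xi$.

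Critical values may coincide, so we separate them. The discriminant of $e\,(\Pi(e,0)-z)$ with respect to $e$ is a polynomial in $z$ of degree $2m+1$, with leading coefficient $\pm(2m)^{2m}$. By Chebyshev's lower bound for monic polynomials, its modulus is at least $e^{-CL^3}$ for some $z\in[0,\rho^{-16m}]$. Fix this $z$. Let
\[
E_0=0,\ E_1(\xi),\dots,E_{2m}(\xi)
\]
be the roots of $e\,(\Pi(e,\xi)-z)$, and let $\cD(\xi)=\prod_{i<j}(E_i-E_j)^2$. Then $\cD$ is holomorphic, $|E_j|\le e^{CL}$, $|\cD|\le e^{CL^3}$ and $|\cD(0)|\ge e^{-CL^3}$. At a critical value $e$ of $G^\flat$ we have $\prod_{j\ge1}|e-E_j|=z$. Hence every critical value lies within $\rho^{-8}$ of some $E_j$.

Let $\mathcal V$ be the finite set of unit vectors in $\R^{n-1}$ directed along a coordinate vector or along the sum of two. Call a real $\xi$ with $|\xi|\le c_1\rho$ {\sl stable} if
\[
|\cD(\xi)|\ge e^{-L^5}\qquad\text{and}\qquad\cD(\xi+\zeta v)\ne0\quad\text{for }v\in\mathcal V,\ \zeta\in\C,\ |\zeta|\le L^{10}.
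\]
By (M3), the first condition fails on a set of measure at most $Ce^{-cL^2}\rho^{n-1}$. On a complex line through a point satisfying it, Jensen's formula allows at most $CL^5$ zeros of $\cD$ within distance $3c_1\rho$. By Fubini's theorem the unstable $\xi$ have measure at most $CL^{15}\rho^{n-2}$.

Put $d(e,\xi)=\min_j|e-E_j(\xi)|$, so that $d\le|e|\le C$. We {\sl retain} a point if one of the following holds:
\[
\text{(a)}\ \ d\ge L^2/\rho;\qquad\qquad\text{(b)}\ \ d\ge\rho^{-4}\ \text{ and $\xi$ is stable}.
\]
By \eqref{area}, the other points have measure at most
\begin{equation}\label{exc}
C\rho^{n-1}(L\rho^{-4})^{1/2}+CL^{15}\rho^{n-2}(L^3/\rho)^{1/2}\le C\rho^{n-9/4}.
\end{equation}
We now fix a retained point, with values $e_0$, $\xi_0$ and $d$.

\subsection{The action as a contour integral}

The function $G^\flat(\xi_0,\cdot)$ is a proper map from $\C/2\pi\Z$ to $\C$, with no critical value in $|e-e_0|<d/2$. Its inverse branches $q(e)$ on this disc are univalent. A branch that is real at $e_0$ maps the real diameter to an interval of length at most $2\pi$. Koebe's theorems then give
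\[
|q'(e)|\asymp|q'(e_0)|\le C/d\qquad\text{for }|e-e_0|\le d/4 .
\]
By \eqref{trunc}, $|G_q|\ge cd$ at every real $q$ with $|G-e_0|\le d/5$. By \eqref{morse}, $|N_P|\ge c|\tilde X|$ and $N_q=G_q+O(|\tilde X|)$. So our point is $\rho^{-C}$--regular. Its orbit stays in $|p|<\rho/2$, because $X$ is bounded on it.

If the orbit is a rotation, let $\Gamma$ be the real circle. If it is a libration, let $q^\flat_\pm(e)$ be the branches at its two turning points, and let $\kappa>0$ be a small constant. In this case $\Gamma$ consists of the segment $[q_-^\flat(e_0-\kappa d),q_+^\flat(e_0-\kappa d)]$, run in both directions, and of the two loops $q_\pm^\flat(\{|e-e_0|=\kappa d\})$. Each loop lies in $|\Im q|\le\sigma/4$ and surrounds exactly one zero of $W$. With a suitable orientation of the orbit,
\begin{equation}\label{A}
\cA(e,\xi)=\frac1{2\pi}\oint_\Gamma\sqrt W\,dq+\cA_1(e,\xi).
\end{equation}
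For librations $\cA_1=0$. For rotations $\pm\cA_1$ is $P_*$ plus the average of $Y$. Subtracting an affine function of $\xi$ from $\cA$ does not change the twist, so we may assume that $\cA_1=O(L^2/\rho)$ for $|\xi-\xi_0|\le L$.

Put $T_0=\partial_e\cA(e_0,\xi_0)$. By \eqref{W}, $T_0$ is comparable to the real integral $\int(e_0-G)^{-1/2}dq$ over the orbit. Hence $T_0\ge c$; for librations this follows from $e_0-G\le C(q-q_-)(q_+-q)$. At $\xi=\xi_0$ we have
\begin{equation}\label{Gamma}
|e_0-G^\flat|\ge\kappa d\ \text{ on }\Gamma,\qquad \operatorname{length}\Gamma\le C,\qquad\oint_\Gamma\frac{|dq|}{|e_0-G^\flat|^{1/2}}\le CT_0 .
\end{equation}
For the last bound, note that each loop has length comparable to that of the adjacent real interval on which $\kappa d\le e_0-G^\flat\le2\kappa d$. In particular $\cA$ is holomorphic and bounded on a ball of radius $\rho^{-C}$ about $(e_0,\xi_0)$.

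\subsection{Following the critical values}

\begin{lemma}\label{follow}
There is a real--analytic germ $\phi$ at $\xi_0$, with $\phi(\xi_0)=e_0$, such that $\Phi(t,\xi):=\cA(\phi(\xi)+t,\xi)$ satisfies, at $(0,\xi_0)$,
\[
|\phi'|+|\phi''|\le C/L,\qquad|\Phi_{t\xi}|+|\Phi_{\xi\xi}|\le CT_0/L .
\]
\end{lemma}

\begin{proof}
Let $v\in\mathcal V$ and $\xi=\xi_0+\zeta v$. We show that $\phi$, $\Phi(0,\cdot)$ and $\Phi_t(0,\cdot)$ continue holomorphically to $|\zeta|<L$, with bounds $C$, $C$ and $CT_0$ respectively. Cauchy's estimates and polarization then give the lemma.

In case (a) take $\phi\equiv e_0$. On this disc $G$ changes by $O(L/\rho)=O(d/L)$. So the contour $\Gamma$ can be kept fixed, and \eqref{Gamma} gives the bounds.

In case (b) the $E_i$ are holomorphic and distinct for $|\zeta|\le L^{10}$. Their differences are at most $e^{CL}$ in modulus, and at least $e^{-2L^5}$ at $\zeta=0$. The Borel--Carath\'eodory inequality for $\log(E_i-E_j)$ gives
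\[
(E_i-E_j)(\xi)=(E_i-E_j)(\xi_0)\,\big(1+O(1/L)\big),\qquad|\zeta|\le L^4 .
\]
Let $E_j(\xi_0)$ be a root nearest to $e_0$, and let $E_{j'}(\xi_0)$ be its complex conjugate. Put
\[
\phi(\xi)=e_0+\tfrac12(E_j+E_{j'})(\xi)-\tfrac12(E_j+E_{j'})(\xi_0).
\]
At $\xi_0$, both $|E_j-E_i|$ and $|E_{j'}-E_i|$ are at most $2|e_0-E_i|$. Therefore
\[
\phi(\xi)-E_i(\xi)=\big(e_0-E_i(\xi_0)\big)\big(1+O(1/L)\big)\qquad\text{for all $i$ and }|\zeta|\le L^4 .
\]
Taking $i=0$ shows that $|\phi|\le C$. The same formula shows that $\phi(\xi)$ is never a critical value of $G^\flat(\xi,\cdot)$.

In the variable $Z=e^{iq}$ we can thus write
\begin{equation}\label{prod}
G^\flat(\xi,q)-\phi(\xi)=e^{-\sigma m}Z^{-m}\prod_{i=1}^{2m}\big(Z-Z_i(\zeta)\big),\qquad|\zeta|\le L^4,
\end{equation}
with distinct holomorphic roots satisfying $|Z_i|\asymp1$. Put $Z_0=0$. At $\zeta=0$ the inverse branches of $G^\flat$ on $|e-e_0|<d/2$ have disjoint images, and each image contains a disc of radius $e^{-CL}$ about its root. So $|Z_i(0)-Z_j(0)|\ge e^{-CL}$. A second use of Borel--Carath\'eodory gives
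\[
Z_i(\zeta)-Z_j(\zeta)=\big(Z_i(0)-Z_j(0)\big)\big(1+O(L^{-2})\big),\qquad|\zeta|\le L .
\]
In other words, the map $Z_i(0)\mapsto Z_i(\zeta)-Z_i(0)$ has Lipschitz constant $O(L^{-2})$. Extend it to a map $\chi_\zeta:\C\to\C$ by Whitney's operator \cite[Ch.~VI]{St}. This operator is linear and multiplies Lipschitz constants by at most an absolute factor. In particular $\chi_\zeta$ is holomorphic in $\zeta$.

Now transport $\Gamma$ by $Z\mapsto Z+\chi_\zeta(Z)$. Both $Z$ and each $Z-Z_i$ are multiplied by $1+O(L^{-2})$. So the contour stays in $|\Im q|\le\sigma/2$, its length element changes by a bounded factor, and \eqref{prod} is multiplied by $1+O(1/L)$. By \eqref{trunc}, $W$ does not vanish on it. The integrals of $\sqrt W$ and $W_e/\sqrt W$ over the transported contour give the required continuations, and \eqref{Gamma} gives their bounds.
\end{proof}

\subsection{Conclusion of the proof of Part II}

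Put $S(t,x)=\cA(e(t,x),\xi_0+x)$, where
\[
e(t,x)=e_0+t+\phi'(\xi_0)\cdot x-\big[\hat h(\xi_0+x)-\hat h(\xi_0)-\hat h'(\xi_0)\cdot x\big].
\]
The change $(t,x)\mapsto(E,\xi)$ is affine with determinant $1$. By implicit differentiation, the twist equals $|\det S''|/|S_t|^{n+2}$. At the origin, Lemma~\ref{follow} gives
\[
S_{xx}=-T_0\big(\hat h''+O(1/L)\big),\qquad S_{xt}=O(T_0/L),\qquad l:=-S_{xx}^{-1}S_{xt}=O(1/L).
\]
Restrict $W$ to the line $x=tl$, setting $\tilde W(t,q)=\frac12a(\xi_0)W(e(t,tl),\xi_0+tl,q)$. By \eqref{W}, on any fixed disc in $t$,
\begin{equation}\label{line}
\tilde W(t,q)=t+e_0-G(\xi_0,q)+O(1/L).
\end{equation}
Choose $\delta=\rho^{-C}$ such that $S$ is holomorphic and bounded on the ball of radius $8\delta$. We claim that
\begin{equation}\label{claim}
\eta:=\max\{|\det S''|:\ (t,x)\text{ real},\ |(t,x)|\le\delta\}\ge\exp(-L^C).
\end{equation}

For a rotation, $\det S''/\det S_{xx}$ at the origin equals $\frac{d^2}{dt^2}S(t,tl)$ at $t=0$. Up to a factor $\asymp1$ and an error $O(L^2/\rho)$, this is
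\[
\int_0^{2\pi}\big(2\tilde W\tilde W_{tt}-\tilde W_t^2\big)\tilde W^{-3/2}dq ,
\]
which is at most $-c$ by \eqref{line}. So \eqref{claim} holds.

For a libration we use a quantitative form of the classical fact that a graph with zero Hessian determinant is ruled. Let $y_0=S_x(0)$. Solve $S_x(t,x)=y$ for $x=x(t,y)$ on a ball of radius $\rho^{-C}$ about $(0,y_0)$, and put $\psi(t,y)=S(t,x)-x\cdot y$. Then
\[
\psi_t=S_t,\qquad\psi_y=-x,\qquad\psi_{tt}=\det S''/\det S_{xx}.
\]
Thus $|\psi_{tt}|\le\rho^C\eta$ at real points. The derivatives of $\psi$ up to order four are $O(\rho^C)$. Interpolation gives $|x_{tt}|=|\psi_{tty}|\le\rho^C\sqrt\eta$ on a smaller ball; here we may assume $\eta\le1$. Since $x_t(0,y_0)=l$, we obtain, for $0\le t\le\theta:=\rho^{-C}$,
\[
|x(t,y_0)-tl|+|\nabla S(t,x(t,y_0))-\nabla S(0)|\le\rho^C\sqrt\eta .
\]
Hence $\frac d{dt}S(t,tl)$ varies by at most $\rho^C\sqrt\eta$ on $[0,\theta]$. Up to a constant factor, this derivative is the function $T$ associated with $\tilde W$ in Corollary~\ref{isoW}. By \eqref{line} the corollary applies when $\rho$ is large and $\theta$ is a high enough power of $1/\rho$. It gives \eqref{claim}.

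By \eqref{claim} and (M3), after increasing $C$, the twist is at least $\exp(-L^C)$ on the real ball $|(t,x)|\le\delta$, outside a set of measure $Ce^{-cL^2}$. In phase space this set has measure at most $\rho^Ce^{-cL^2}$, because the periods are $O(\rho^C)$. The orbits parametrized by the ball fill a $\rho^{-C}$--neighbourhood of our point, so $\rho^C$ such families cover all retained points. The total loss $\rho^Ce^{-cL^2}$ is negligible compared with \eqref{exc}. \qed

\section{Proof of the Main Theorem and of the lower bound}

\subsection{Application of the Twist Theorem}

Let $Q$ be a kept cube of side $R$ with $\Lambda=\Z k$, and let $N=\sh_1+\tilde g$ as in \S\ref{nf}. Let $\nu$ be the unit vector along $k$ and put $a(p)=\nu\cdot\sh_1''(p)\nu$. For convex $h$ one has $|a|\asymp1$. In general $a$ may vanish, and we rescale according to its size. With $\mu$ as in \eqref{mu}, put
\[
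\rho(\lambda)=\min\big\{R\lambda^{1/2},\ \lambda^{3/2}(\mu\e)^{-1/2}\big\}.
\]
Define $\lambda_*$ by $\rho(\lambda_*)=\rho_0$, where $\rho_0$ is given by Theorem~\ref{twist} for $\sigma=s/24$ and for the constant $B$ found below, which does not depend on $\rho_0$. If $R_0$ is large and $\e$ is small, then
\begin{equation}\label{lam}
\max\{R^{-2},(\mu\e)^{1/3}\}\le\lambda_*\le1 .
\end{equation}

For $p\in Q^*$ let $\lambda_p=\max\{|a(p)|,\lambda_*\}$ and introduce the Euclidean norm
\[
|v|_p^2=\lambda_p|v|^2+|v^\perp|^2+\lambda_p^{-1}\big(\nu\cdot\sh_1''(p)v\big)^2,
\]
where $v^\perp$ is the component of $v$ orthogonal to $\nu$. Then $\lambda_p\le|\nu|_p^2\le2\lambda_p$, and the determinant of this quadratic form is at most $C$. Splitting $v$ and $w$ along $\nu$ and $\nu^\perp$ shows that $|v\cdot\sh_1''(p)w|\le C|v|_p|w|_p$. Since $|\det\sh_1''|\ge c$, the determinant of the form is also at least $c$.

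Fix $p_1\in2Q$, and write $\lambda=\lambda_{p_1}$ and $\rho=\rho(\lambda)$. Let the columns of $\mathcal M$ be an orthonormal basis for $|\cdot|_{p_1}$, the first being parallel to $\nu$. Set
\[
p=p_1+\sqrt\mu\,\mathcal M(P,\xi),\qquad q=k\cdot x .
\]
The $\xi$ are first integrals of $N$. Up to a constant change of time, $(P,q)$ moves according to the Hamiltonian $N/\mu$. Since $|\mathcal M|\le\lambda^{-1/2}$, the complex ball $|(P,\xi)|<\rho$ lies within distance $R$ of $p_1$. The Hessian of $\sh_1/\mu$ in the new variables is $\mathcal M^T\sh_1''\mathcal M$. At the origin it is bounded, and its determinant is at least $c$ in modulus. By \eqref{h1} and \eqref{lam}, its variation on the ball is at most
\[
C\lambda^{-3/2}\sqrt\mu\,\rho\,(\sqrt\e+R^{-3})\le C .
\]
So, by \eqref{mu}, $N/\mu$ satisfies the standing hypotheses of Theorem~\ref{twist} with a fixed $B$.

Let $\cE(p_1,t)$ be the real ellipsoid $|(P,\xi)|\le t\rho$. If $|\nu\cdot\sh_1'(p_1)|\ge2\rho\sqrt\lambda$, Part I shows that every point over $\cE(p_1,c_1)$ is good. In any case, the proportion of points over it that are not good is at most $C\rho^{-9/4}$. This follows from Part II if $\lambda=|a(p_1)|$, and it is trivial if $\lambda=\lambda_*$, since then $\rho=\rho_0$.

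To sum these estimates we use the covering argument for slowly varying metrics \cite[\S1.4]{Ho}. On $\cE(p_1,t)$ the rescaled Hessian varies by $O(t)$. For $p\in\cE(p_1,c)$ this gives $\lambda_p\asymp\lambda$ and $|\cdot|_p\le C|\cdot|_{p_1}$. The determinants being comparable, $|\cdot|_p\asymp|\cdot|_{p_1}$. Choose a maximal disjoint family of ellipsoids $\cE(p_i,c_2)$ with $p_i\in2Q$. If $c_2$ is small enough, the $\cE(p_i,c_1)$ cover $2Q$.

Suppose that $|\nu\cdot\sh_1'(p_i)|<2\rho(\lambda_{p_i})\sqrt{\lambda_{p_i}}$, and let $\lambda$ be the power of $2$ in $[\lambda_{p_i},2\lambda_{p_i})$. By \eqref{h1} and \eqref{lam}, $\cE(p_i,c_2)$ is contained in
\[
Y_{Q,\lambda}:=\big\{p\in Q^*:\ |\nu\cdot\sh''\nu|\le C\lambda,\ |\nu\cdot\sh'|\le C\rho(\lambda)\sqrt\lambda\big\}.
\]
Hence the points of $2Q\times\T^n$ that are good for none of the ellipsoids have measure at most
\begin{equation}\label{loss}
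C\sum_\lambda\rho(\lambda)^{-9/4}\meas Y_{Q,\lambda},
\end{equation}
where $\lambda$ runs over the powers of $2$ in $[\lambda_*,C]$.

\subsection{Application of the KAM theorem}

The following is \cite[Theorem 1]{BC18}, also stated as \cite[Theorem 7.1]{BC17}, with all its parameters bounded by powers of a single one.

\begin{theorem}\label{KAM}
There is $C=C(n)$ with the following property. Let $0<\eta\le\frac12$, and let $D\subset\R^n$ be any set of diameter at most $1/\eta$. Let $E(I)$ and $F(I,\psi)$ be real--analytic on $D_\eta\times\T^n_\eta$. Assume that $|E''|\le1/\eta$ and $\sup|F|\le\eta^C$ there, and that $|\det E''|\ge\eta$ on $D$. Then KAM tori of $E+F$, which are graphs over $\T^n$, cover $D\times\T^n$ up to a set of measure $\eta^{-C}(\sup|F|)^{1/2}$.
\end{theorem}

No bound on $E'$ is required, so affine functions of the actions may be ignored in the estimates.

Let $Q$ be as above. Complete $k$ to a unimodular matrix $A$ with first row $k$ and $|A|+|A^{-1}|\le C|k|^{n}$ (see \cite[\S2]{BC17}). Put $\varphi=Ax$ and $p=p_Q+A^TJ$. Then $N$ depends only on $J$ and on $q=\varphi_1$. Since $k$ is resonant for $Q$, we have $|N|\le R^C$ after subtracting an affine function of $\hat J=(J_2,\dots,J_n)$.

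For each ellipsoid, $\xi$ is an affine function of $\hat J$ and $P$ is an affine function of $J$. The linear part of this change and its inverse are $O(R^C)$. So, in the variables $(J,q)$, every good point is $R^{-C}$--regular and has twist at least $\exp(-\log^CR)$.

By Lemma~\ref{AA}, the good points are covered by $R^C$ action--angle charts with widths of analyticity $R^{-C}$. In each chart apply Theorem~\ref{KAM} to the set of actions of good points, with $\eta=\exp(-\log^CR)$ and $|F|\le Ce^{-K_Rs/12}$. The smallness condition holds if $R_0$ is large. The good points that lie on none of the resulting tori have measure at most
\begin{equation}\label{kamloss}
\exp(\log^CR)\,e^{-K_Rs/24}\le CR^{-3}\meas Q .
\end{equation}
The tori have rank $n$ when they come from rotations, and rank $n-1$ when they come from librations.

If $Q$ is a kept cube with $\Lambda=\{0\}$, Theorem~\ref{KAM} applies directly to $\sh_1+\sff_*$, and \eqref{kamloss} is the only loss.

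\subsection{Summation over scales}

We add up the losses in the measure $\meas_\e$. The discarded cubes contribute $C\e$. By Lemma~\ref{cubes}, the terms \eqref{kamloss} contribute at most
\[
CR_1^{-3}+C\e\sum_RK_R^CR^{-1}\le C\e .
\]
It remains to sum \eqref{loss}. By \eqref{lam},
\begin{equation}\label{sum}
\sum_\lambda\lambda^{3/2}\rho(\lambda)^{-5/4}\le\sum_\lambda\Big(R^{-5/4}\lambda^{7/8}+(\mu\e)^{5/8}\lambda^{-3/8}\Big)\le C\big(R^{-5/4}+\sqrt{\mu\e}\big).
\end{equation}
For fixed $R$ the balls $Q^*$ have bounded overlap. For fixed $R$, $k$ and $\lambda$ we may therefore bound $\sum_Q\meas_\e Y_{Q,\lambda}$ by (H2), with
\[
t_1=C|k|^2\lambda,\qquad t_2=C|k|\sqrt\e\,\rho(\lambda)\sqrt\lambda\le C|k|\sqrt\e R .
\]

For $R=R_1$, take for $l$ a coordinate vector independent of $k$, and $t_3=C|k|$. Then
\[
\sum_Q\meas_\e Y_{Q,\lambda}\le C|k|^{\tau+4}\sqrt\e\,\rho(\lambda)\lambda^{3/2}.
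\]
By \eqref{sum} and the definition of $\mu$, this scale contributes at most
\[
C\sqrt\e\,K_{R_1}^CR_1^{-5/4}+C\e\sum_{k\ne0}|k|^{-n-1}\le C\e ,
\]
because $R_1^{-5/4}\le C\e^{9/16}$.

For $R<R_1$, one of the two vectors in Lemma~\ref{cubes} is independent of $k$. Take it as $l$, with $t_3=C\sqrt\e RK_R$, and sum over $k$, $l$ and $\lambda$. These scales contribute at most
\[
C\e\sum_{R<R_1}K_R^C\big(R^{-1/4}+R\sqrt\e\big)\le C\e ,
\]
because $R_1\sqrt\e\le\e^{1/20}$. Theorem~\ref{main} is proved. \qed

\subsection{Proof of Theorem~\ref{lower}}

KAM tori are minimal sets, so distinct ones are disjoint. It therefore suffices to find KAM tori of rank $n-2$ that fill a subset of $\Omega\times\T^n$ of measure $c\e$.

After replacing $\Lambda$ by the set of all integer points in its span and making a unimodular change, we may take $\Lambda=\Z^2\times\{0\}$. Split $x=(x',x'')$ and $p=(p',p'')$ accordingly, and let $V(x')$ be the average of $f(y_0,x)$ over $x''$. Consider the model
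\[
H_0=\tfrac12h''(y_0)p\cdot p+V(x')=\tfrac12A(p'+Bp'')\cdot(p'+Bp'')+V(x')+\tfrac12\hat Ap''\cdot p'' .
\]
Here $\hat A$ is invertible, and we may assume that $A$ is positive definite.

We require that $V$ have a non--degenerate local minimum at which $\frac12Ap'\cdot p'+V$ has no resonance of order at most $4$ and has an invertible Birkhoff matrix $\beta$. This condition is open. It is also dense. Indeed, small trigonometric polynomials in $x'$ produce every small change of the $4$--jet of $V$ at a minimum, and the quartic terms change $\beta$ by an arbitrary symmetric matrix.

Near the minimum, $x'$ is a real coordinate, so a symplectic shear removes $Bp''$. In Birkhoff variables,
\[
H_0=\text{const}+\alpha\cdot I+\tfrac12\beta I\cdot I+\tfrac12\hat Ap''\cdot p''+O(|I|^{5/2}).
\]
Restrict to $\delta<I_1,I_2<2\delta$ and $|p''|<\delta$, and divide the actions by $\delta$ and the energy by $\delta^2$. The remainder becomes $O(\delta^{1/2})$. For a fixed small $\delta$, Theorem~\ref{KAM} gives tori of rank $n-2$ filling half of this region. It still does so if we add to $H_0$ any affine function of $p''$ and a sufficiently small holomorphic perturbation.

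Near $y_0$, the set $\Sigma=\{\partial_{y'}h=0\}$ is a manifold of dimension $n-2$, on which $\omega''=\partial_{y''}h$ is a coordinate. Fix large $\varrho$ and $K$. Choose a closed ball $\Sigma_0\subset\Sigma$ close to $y_0$ on which $l\cdot\omega''\ne0$ for $0<|l|\le K$; for $n=2$ it is the point $y_0$. For $y_1\in\Sigma_0$ and small $\e$, Lemma~\ref{NF} applies at $y_1/\sqrt\e$. Move the origin of $p$ to this point. On $|p|<1$ the resulting Hamiltonian is
\[
\text{const}+\e^{-1/2}\omega''(y_1)\cdot p''+H_0+O\big(|y_1-y_0|+\varrho^{-2}+e^{-cK}+\sqrt\e\big).
\]
So tori of rank $n-2$ fill a set of measure $c\e^{n/2}$ over the ball of radius $C\sqrt\e$ about $y_1$. There are at least $c\e^{-(n-2)/2}$ disjoint such balls. \qed

\appendix

\section{Properties of the class $\cH$}\label{appA}

\begin{proof}[Proof of Proposition~\ref{class}]
(i) The set in (H2) is empty if $t_1<c$. Moreover $h'$ is a diffeomorphism, and some $2\times2$ minor of $(k,l)$ is a non--zero integer. So the set always has measure at most $Ct_2t_3$.

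(ii) Let $z=(v,S)$ range over a closed ball, and let $h_z$ be the modified function. For an orthonormal pair $\nu=(\nu_1,\nu_2)$ put
\[
F=(\nu_1\cdot h_z''\nu_1,\ \nu_1\cdot h_z',\ \nu_2\cdot h_z').
\]
For a non--empty $I\subseteq\{1,2,3\}$ let $F_I$ be the corresponding group of components, and define
\[
\delta(\nu,z)=\min_I\min_{y\in\Omega'}\Big(|F_I|^2+\det\big(\partial_yF_I\,\partial_yF_I^T\big)\Big).
\]
This is a continuous subanalytic function on a compact set. For fixed $\nu$ and $y$, the map $z\mapsto F$ is affine and onto. By parametric transversality, for each $\nu$ we have $\delta(\nu,z)>0$ for almost every $z$.

Let $\varrho(t)$ be the supremum, over all $\nu$, of the radii of balls contained in $Z_{\nu,t}:=\{z:\delta(\nu,z)\le t\}$. By compactness $\varrho(t)\to0$ as $t\to0$. Since $\varrho$ is subanalytic, $\varrho(t)\le Ct^c$. Every point of $Z_{\nu,t}$ lies within $\varrho(t)$ of its boundary. In a bounded subanalytic family of sets with empty interior, the $\varrho$--neighbourhoods have volume $O(\varrho)$, uniformly \cite[Ch.~5]{YC}. Hence $\meas Z_{\nu,t}\le Ct^c$, uniformly in $\nu$.

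Let $\nu(k,l)$ be the Gram--Schmidt orthonormalization of $(k,l)$. By the Borel--Cantelli lemma there is $\tau_1$ such that, for almost every $z$,
\[
\delta:=\delta(\nu(k,l),z)\ge c(z)(|k|+|l|)^{-\tau_1}\qquad\text{for all independent }k,l .
\]
The set in (H2) is contained in $\{|F_i|\le t_i',\ i=1,2,3\}$, where $t'=(t_1,t_2,2|k||l|t_3)$. Let $I=\{i:t_i'\le\sqrt\delta/4\}$. On this set the Gram determinant of $F_I$ is at least $\delta/2$. So the set is covered by $C\delta^{-C}$ balls on each of which $F_I$, completed by some of the coordinates $y_j$, is a chart with Jacobian at least $c\sqrt\delta$. Its measure is therefore at most
\[
C\delta^{-C}\prod_{i\in I}t_i'\le C\delta^{-C}t_1't_2't_3' ,
\]
and this bound is trivial when $I$ is empty. Thus (H2) holds.
\end{proof}

\section{Action--angle variables near a regular orbit}

\begin{lemma}\label{AA}
Let $0<\delta\le\frac12$, and let $\gamma\subset\{|J|\le1/\delta\}\times\T$ be a $\delta$--regular orbit of $N(J_1,\hat J,q)$. Assume that $|N|\le1/\delta$ on its complex $\delta$--neighbourhood. Then the Liouville--Arnold map $(I,\psi)\mapsto(J,\varphi)$ is holomorphic for $|I-I_0|<2\delta^C$ and $|\Im\psi|<\delta^C$, where $I_0$ is the action of $\gamma$. It takes values in the complex $\delta$--neighbourhood of $\gamma\times\T^{n-1}$. The real image of $\{|I-I_0|<\delta^C\}\times\T^n$ contains the $\delta^{C'}$--neighbourhood of this torus. The constants depend only on $n$.
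\end{lemma}

\begin{proof}
Let $(E_0,\hat J_0)$ be the values on $\gamma$. On the normal line at a point of $\gamma$, the implicit function theorem gives a holomorphic point $z(E,\hat J)$ of energy $E$. Flowing it for a complex time $t$ gives a chart $(t,E,\hat J)$ of radius $\delta^C$. This chart and its inverse have derivatives $O(\delta^{-C})$.

In each chart the orbit is a single arc, and the orbit lies in a region of size $1/\delta$. So its period lies between $\delta^C$ and $\delta^{-C}$, and it is covered by a chain of $\delta^{-C}$ charts, each centred well inside the preceding one. The transition maps are translations $t\mapsto t+\tau_j(E,\hat J)$, with $|\nabla\tau_j|\le\delta^{-C}$. Under composition these translations add up. Hence, for $|(E,\hat J)-(E_0,\hat J_0)|<\delta^C$ with a larger $C$, the solution $Z(t,E,\hat J)$ issuing from the first normal line is holomorphic in a $\delta^C$--neighbourhood of a full period. Its period $T=\sum\tau_j$ is holomorphic too, and both have derivatives $O(\delta^{-C})$.

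The Liouville--Arnold variables are $I_1=\frac1{2\pi}\oint J_1\,dq$ and $\hat I=\hat J$, with
\[
(J_1,q)=Z\Big(\frac{T\psi_1}{2\pi},E,\hat I\Big),\qquad
\hat\varphi=\hat\psi+\int_0^{T\psi_1/2\pi}\big(\partial_{\hat J}N-\partial_{\hat I}E\big)\,dt .
\]
Since $|\partial_EI_1|=|T|/2\pi\ge\delta^C$, the function $E(I)$ satisfies bounds of the same kind. The claims follow.
\end{proof}

\section{Miscellanea from function theory}\label{appC}

\noindent
(M1) {\sl Two--constants theorem.} Let $\phi$ be holomorphic on the unit disc, with $|\phi|\le1$, and let $\eta\le1$. If $|\phi|\le\eta$ on $(-1,0]$, then $|\phi(\zeta)|\le\eta^{c(1-|\zeta|)}$. If $|\phi|\le\eta$ on $[0,t)$, where $0<t\le1$, then $|\phi(\zeta)|\le\eta^{c/\log(2/t)}$ for $|\zeta|\le\frac12$. The exponents are lower bounds for the harmonic measure of the slit.

\medskip\noindent
(M2) {\sl Theorems of Koebe and Prawitz} \cite[Ch.~2]{Du}. If $\phi$ is univalent on the unit disc and $|\zeta_1|,|\zeta_2|\le\varrho<1$, then, with absolute constants,
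\[
|\phi(\zeta_1)-\phi(\zeta_2)|\ge c(1-\varrho)^2|\phi'(0)||\zeta_1-\zeta_2|,\qquad
\int_0^{2\pi}|\phi(\varrho e^{it})-\phi(0)|^{1/4}dt\le C|\phi'(0)|^{1/4}.
\]

\noindent
(M3) {\sl Measure of sublevel sets.} Let $\phi$ be holomorphic on the ball of radius $4\varrho$ in $\C^m$, with $|\phi|\le e^{A}$ and $A\ge1$. Suppose that $|\phi(x_0)|\ge e^{-A}$ at some real $x_0$ with $|x_0|\le\varrho$. Then, with constants depending only on $m$,
\[
\meas\{x\in\R^m:\ |x|\le\varrho,\ |\phi(x)|\le e^{-tA}\}\le Ce^{-ct}\varrho^m,\qquad t\ge1 .
\]
This follows by applying Cartan's estimate \cite[Lecture 11]{Le} on each line through $x_0$ and integrating in polar coordinates.

\begin{thebibliography}{99}
\small
\bibitem{AKN} V.~I. Arnold, V.~V. Kozlov, A.~I. Neishtadt, {\sl Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed., Springer, 2006 (see p.~285).
\bibitem{BBCZ} S. Barbieri, L. Biasco, L. Chierchia, D. Zaccaria, Singular KAM theory for convex Hamiltonian systems, arXiv:2507.12101.
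\bibitem{BC17} L. Biasco, L. Chierchia, KAM Theory for secondary tori, arXiv:1702.06480.
\bibitem{BC18} L. Biasco, L. Chierchia, Explicit estimates on the measure of primary KAM tori, Ann. Mat. Pura Appl. {\bf197} (2018); arXiv:1612.01903.
\bibitem{BC23} L. Biasco, L. Chierchia, Measure of primary and secondary KAM tori in mechanical systems, Annals of Mathematics; preprint version: Singular KAM Theory, arXiv:2309.17041.
\bibitem{Du} P.~L. Duren, {\sl Univalent Functions}, Springer, 1983.
\bibitem{Ho} L. H\"ormander, {\sl The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{LL} L.~D. Landau, E.~M. Lifshitz, {\sl Mechanics}, 3rd ed., Pergamon, 1976.
\bibitem{Le} B.~Ya. Levin, {\sl Lectures on Entire Functions}, Amer. Math. Soc., 1996.
\bibitem{MNT} A.~G. Medvedev, A.~I. Neishtadt, D.~V. Treschev, Lagrangian tori near resonances of near--integrable Hamiltonian systems, Nonlinearity {\bf28} (2015), 2105--2130.
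\bibitem{Po} J. P\"oschel, Nekhoroshev estimates for quasi--convex Hamiltonian systems, Math. Z. {\bf213} (1993), 187--216.
\bibitem{St} E.~M. Stein, {\sl Singular Integrals and Differentiability Properties of Functions}, Princeton Univ. Press, 1970.
\bibitem{YC} Y. Yomdin, G. Comte, {\sl Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. {\bf1834}, Springer, 2004.
\end{thebibliography}

\end{document}
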